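# Counterexamples to the double variational principle for mean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit subshift of $[0,1]^{\mathbb Z}$ that has mean dimension $0$, has metric mean dimension at least $1$ for every compatible metric, and has no nontrivial factor of finite entropy. We also show that, for free actions of $\mathbb Z^d$ and $\mathbb R^d$, the mean dimension and the minimax rate distortion dimension can be any pair $0\le a\le b\le\infty$. This disproves conjectures of Gutman–Lindenstrauss–Tsukamoto, Lindenstrauss–Tsukamoto and Tsukamoto. The main tool is a lower bound for rate distortion dimension in terms of the $\mathbb Z/p$-genus of sets of periodic points.

## 1. Introduction

A *system* is a continuous action of $\mathbb Z^d$ or $\mathbb R^d$ on a nonempty compact metrizable space $X$. All metrics are compatible with the topology. Put
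$$\operatorname{rd}(X)=\inf_{\mathbf d}\ \sup_{\mu}\ \underline{\operatorname{rdim}}(X,\mathbf d,\mu),$$
where $\mathbf d$ ranges over metrics and $\mu$ over invariant probability measures. For every system and every metric,
$$\operatorname{mdim}(X)\le \operatorname{rd}(X)\le \underline{\operatorname{mdim}}_M(X,\mathbf d)\le\overline{\operatorname{mdim}}_M(X,\mathbf d).\tag{1}$$
See [LW, LT] for $\mathbb Z$ and [HY] for $\mathbb Z^d$. For $\mathbb R^d$, the first inequality is the main theorem of [T23] with zero potential.

Three conjectures assert that Gromov's mean dimension is determined by entropy.

* **(I)** Every system has a metric whose metric mean dimension equals its mean dimension. See [GLT, §1.3], [LT, Problem 1.6] and [T23, Conjecture 3.8].
* **(II)** *The double variational principle:* $\operatorname{mdim}(X)=\operatorname{rd}(X)$ for every system. See [LT, Problem 1.5] and [T23, Conjecture 1.4].
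* **(III)** Every $\mathbb Z^d$-system of zero mean dimension is an inverse limit of systems of finite entropy. See [GLT, Conjecture 1.1 and §1.3].

### Previous results

Lindenstrauss [L99] proved (III), and (I) for lower metric mean dimension, for extensions of free minimal $\mathbb Z$-systems. These results were extended to systems with the marker property in [Gu, GLT]. Under the marker property, Lindenstrauss and Tsukamoto [LT] proved (II), and (I) for upper metric mean dimension. See [T20] for potentials and [HY] for $\mathbb Z^d$.

Most recently, Gutman, Pessil and Wang [GPW] proved (I) and (II) for $\mathbb Z$-systems whose mean dimension equals Meyerovitch's dynamical dimension [Me]. All three conjectures remained open, even for $\mathbb Z$; see [GPW, §1].

Free systems without the marker property were constructed in [TTY, Sh, DL]. The Dranishnikov–Levin example [DL] disproves the embedding conjecture. It is isometric, however, so it satisfies (I)–(III).

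### New results

All three conjectures are false. The simplest counterexample is
$$\Big\{x\in[0,1]^{\mathbb Z}:\ \#\big\{0\le v<4^i:\ v<4^i\{2^ix_{n+v}\}<v+1\big\}\le 2^i\ \text{ for all } i\ge1,\ n\in\mathbb Z\Big\},$$
where $\{t\}$ is the fractional part. This is the case $d=m=1$ of the following theorem. A *subshift* is a nonempty closed shift-invariant set.

**Theorem A.** For all $d,m\ge1$ there is a subshift $X_m\subset([0,1]^m)^{\mathbb Z^d}$ with the following properties.

1. $\operatorname{mdim}(X_m)=0$.
2. $\operatorname{rd}(X_m)=m$. In particular, $\underline{\operatorname{mdim}}_M(X_m,\mathbf d)\ge m$ for every metric $\mathbf d$.
3. Every factor of $X_m$ with more than one point has positive lower metric mean dimension for every metric, and hence infinite entropy.

The value $m$ is that of the full shift, so it is the largest possible. For the full shift, the absence of nontrivial finite entropy factors is due to Lindenstrauss [L95].

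The conjectures also fail without periodic points.

**Theorem B.** For every $\eta\in(0,1)$ there is a subshift $Y\subset X_m$ on which $\mathbb Z^d$ acts freely, such that $\operatorname{mdim}(Y)=0$, $\operatorname{rd}(Y)\ge m-\eta$, and $Y$ is not an inverse limit of systems of finite entropy.

Finally, the inequality in (1) is the only relation between the two sides of (II).

**Theorem C.** Let $G=\mathbb Z^d$ or $\mathbb R^d$, and let $0\le a\le b\le\infty$. There is a free $G$-system $X$ with
$$\operatorname{mdim}(X)=a,\qquad \operatorname{rd}(X)=\min_{\mathbf d}\overline{\operatorname{mdim}}_M(X,\mathbf d)=b.$$

For $(a,b)=(0,\infty)$, the conjectures of [T23] fail for *every* continuous potential $\varphi$. Indeed, the mean dimension with potential is at most $\max\varphi$, while $\sup_\mu\big(\underline{\operatorname{rdim}}+\int\varphi\,d\mu\big)=\infty$ for every metric. Our counterexamples are not minimal, so they do not affect the free minimal case proposed in [T23].

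### Method

The system $X_m$ is defined by local constraints that force zero mean dimension. Along any orbit of the full shift, each constraint is violated only rarely. Deleting all $p$-periodic orbits that ever violate such a constraint lowers the $\mathbb Z/p$-genus only slightly. Morse theory, applied to an equilibrium potential, then turns large genus into an invariant measure of large dimension, whatever the metric.

The $\mathbb Z/p$-index of periodic points was introduced into this subject in [TTY]. Our deletion lemma is in the spirit of the constraint method of [BFZ], and our colouring is a variant of the Kolmogorov–Ostrand covering trick. The partial convexity of Riesz kernels, and its Morse-theoretic consequence, come from the theory of $p$-convexity [HL1, HL2].

## 2. Preliminaries

### 2.1. Dimensions

Logarithms are to base $2$. Let $G$ be $\mathbb R^d$ or $\frac1n\mathbb Z^d$, with the Haar measure that gives $G\cap[0,1)^d$ mass one. Until §6 we use only $G=\mathbb Z^d$. For an action $T$ and an integer $L\ge 1$, put
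$$\mathbf d_L(x,y)=\sup\{\mathbf d(T^ux,T^uy):u\in G\cap[0,L)^d\}.$$

Let $\operatorname{Widim}_\varepsilon(X,\mathbf d)$ be the least dimension of a polyhedron to which $X$ maps continuously with fibres of diameter $<\varepsilon$. Equivalently, it is one less than the least multiplicity of a finite closed cover of mesh $<\varepsilon$. Then
$$\operatorname{mdim}(X)=\lim_{\varepsilon\to0}\lim_{L\to\infty}L^{-d}\operatorname{Widim}_\varepsilon(X,\mathbf d_L).$$

Let $\#(X,\mathbf d,\varepsilon)$ be the least size of an open cover of mesh $<\varepsilon$. Put
$$S(X,\mathbf d,\varepsilon)=\lim_{L\to\infty} L^{-d}\log\#(X,\mathbf d_L,\varepsilon),\qquad R(\mathbf d,\mu,\varepsilon)=\lim_{L\to\infty} L^{-d}\inf I(\mathsf X;\mathsf Y).$$
In the infimum, $\mathsf X$ has law $\mu$, and $\mathsf Y$ is a random element of $L^1(G\cap[0,L)^d,X)$ with
$$L^{-d}\,\mathbb E\int_{G\cap[0,L)^d}\mathbf d(T^u\mathsf X,\mathsf Y_u)\,du<\varepsilon .$$
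We call $\mathsf Y$ a *reproduction with distortion $<\varepsilon$*.

The lower and upper limits of $S/\log(1/\varepsilon)$ as $\varepsilon\to0$ are the metric mean dimensions. Those of $R/\log(1/\varepsilon)$ are the rate distortion dimensions. One always has $R\le S$.

Suppose $\mu$ is supported on a subsystem. Moving each $\mathsf Y_u$ to a nearest point of a finite $\varepsilon$-net of the subsystem gives distortion $<3\varepsilon$. Hence $\operatorname{rd}$ of a subsystem is at most $\operatorname{rd}$ of the whole system.

The shift is $(\sigma^ux)_v=x_{u+v}$. On $([0,1]^m)^{\mathbb Z^d}$ we use the reference metric
$$\mathbf d^0(x,y)=\sup_u2^{-\|u\|_\infty}\|x_u-y_u\|_\infty .$$
The full shift has mean dimension $m$, and metric mean dimension $m$ for $\mathbf d^0$ [LW].

### 2.2. Genus

Let $p$ be prime and $C_p=\mathbb Z/p$. Let $J_k$ be the $k$-fold join of $C_p$. It is a free, $(k-2)$-connected $C_p$-complex.

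The *genus* $\gamma(Z)$ of a metrizable $C_p$-space $Z$ is the least $k$ for which there is an equivariant continuous map $Z\to J_k$. We set $\gamma(\emptyset)=0$, and $\gamma(Z)=\infty$ if there is no such map. The following facts are standard; see [Ba, Chapter 2] and [Ma, §6.2].

* **(G1)** If there is an equivariant continuous map $Z\to Z'$, then $\gamma(Z)\le\gamma(Z')$.
* **(G2)** If $Z$ is compact and $Z'\subset Z$ is closed and invariant, then $\gamma(Z)\le\gamma(Z')+\gamma(Z\setminus Z')$.
* **(G3)** If $Z$ is compact and free, and $Z/C_p$ is homotopy equivalent to a finite CW complex of dimension at most $j$, then $\gamma(Z)\le j+1$.
* **(G4)** (Borsuk–Ulam–Dold.) If $V$ is a real orthogonal representation with no nonzero fixed vector, then its unit sphere has genus $\dim V$.

For (G2), extend a map $Z'\to J_k$ equivariantly to a neighbourhood. Then join it to a map on the complement using an invariant cutoff function. Fact (G3) follows from the connectivity of $J_{j+1}$ and the homotopy invariance of principal bundles.

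If $Z$ is compact, $V$ is as in (G4), and $\Phi:Z\to V$ is continuous and equivariant, these facts give
$$\gamma(\Phi^{-1}(0))\ge\gamma(Z)-\dim V.\tag{2}$$

**Lemma 2.1 (Deletion).** Let $Z$ be a compact $C_p$-space with open subsets $U_1,U_2,\dots$. Suppose that
$$\#\{g\in C_p:gx\in U_i\}\le\eta_ip\quad\text{for all }x\in Z,\qquad\text{where }\sum_i\eta_i<1 .$$
Let $Z'$ be the compact invariant set of points whose orbits miss every $U_i$. Then $\gamma(Z')\ge\gamma(Z)-p\sum_i\eta_i$.

*Proof.* The set $U_i$ is empty when $\eta_ip<1$, so only finitely many sets matter. By induction it suffices to treat one set $U$, with $r=\lfloor\eta p\rfloor<p$.

Choose a continuous $\phi\ge0$ that is positive exactly on $U$. For $x\notin Z'$, normalize $(\phi(gx))_{g\in C_p}$ to a probability vector. It has at most $r$ nonzero entries. This gives an equivariant map from $Z\setminus Z'$ to the $(r-1)$-skeleton of the simplex with vertex set $C_p$.

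That skeleton is free, because $p$ is prime and $r<p$. Hence $\gamma(Z\setminus Z')\le r$ by (G1) and (G3). Now apply (G2). ∎

### 2.3. Periodic points

Let $n_p=\lfloor p^{1/d}\rfloor$, and define $\theta_p:\mathbb Z^d\to C_p$ by
$$\theta_p(u)=\sum_{j=1}^d u_jn_p^{\,j-1}\bmod p .$$
Then $\theta_p(e_1)=1$, and $\theta_p$ is injective on each translate of $\{0,\dots,n_p-1\}^d$. So it is injective on any given finite set once $p$ is large.

Let $\Omega=A^{\mathbb Z^d}$ be a full shift with compact metrizable alphabet. Let $\Omega_p$ be the set of points fixed by $\ker\theta_p$. We identify $\Omega_p$ with $A^{C_p}$, and write $\sigma^g$ for the action of $g\in C_p$.

On $(\mathbb R^k)^{C_p}$ we use the Euclidean norm $\|y\|^2=p^{-1}\sum_g|y_g|^2$. The standard deviation $\operatorname{sd}(y)$ is the distance from $y$ to the subspace of constant vectors, which is the fixed subspace of $C_p$.

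## 3. From genus to rate distortion dimension

The key step is an equivariant Frostman lemma whose hypothesis is topological.

**Lemma 3.1.** Let $C_p$ act orthogonally on a finite-dimensional Euclidean space $E$, with fixed subspace $E_0$. Let $K\subset E$ be compact and invariant, with $\operatorname{dist}(K,E_0)\ge\rho>0$. Suppose $\alpha:=\gamma(K)-3\ge1$. Then for every $t>0$ there is an invariant probability measure $\nu$ on $K$ such that
$$\nu(A)\le\Big(\frac{\operatorname{diam}A+t}{\rho}\Big)^{\alpha}\qquad\text{for all Borel sets }A\subset E .$$

*Proof.* Put $\kappa(x)=(|x|^2+t^2)^{-\alpha/2}$. Among invariant probability measures on $K$, let $\nu$ minimize $\iint\kappa(x-y)\,d\nu(x)\,d\nu(y)$. Let $\mathcal E$ be the minimum, and put
$$\psi(x)=\int\kappa(x-y)\,d\nu(y).$$
The function $\psi$ is smooth and invariant, and it tends to $0$ at infinity. On $E_0$ we have $\psi\le\rho^{-\alpha}$.

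Varying $\nu$ towards the uniform measure on the orbit of $x\in K$ shows that $\psi(x)\ge\mathcal E$. Since $\int\psi\,d\nu=\mathcal E$, it follows that $\psi=\mathcal E$ on $\operatorname{supp}\nu$.

We claim that $\mathcal E\le\rho^{-\alpha}$. This implies the lemma: if $A$ contains a point $x\in\operatorname{supp}\nu$, then
$$\nu(A)(\operatorname{diam}A+t)^{-\alpha}\le\psi(x)\le\rho^{-\alpha}.$$

To prove the claim, let $P$ be a subspace of dimension $\alpha+2$. Write $x_P$ for the orthogonal projection of $x$ to $P$. Differentiation gives
$$\operatorname{tr}\big(\operatorname{Hess}\kappa(x)|_P\big)=\alpha(\alpha+2)\,(|x|^2+t^2)^{-\alpha/2-1}\Big(\frac{|x_P|^2}{|x|^2+t^2}-1\Big)<0.$$
So the Hessian of $-\psi$ has positive trace on every $(\alpha+2)$-plane.

Suppose that $\mathcal E>\rho^{-\alpha}$, and fix $c\in(\rho^{-\alpha},\mathcal E)$. Since $p$ is prime, $N=(E\setminus E_0)/C_p$ is a flat Riemannian manifold. The function $-\psi$ descends to a bounded smooth function $h$ on $N$. The set $N_c=\{h\le-c\}$ is compact, because $\{\psi\ge c\}$ is compact and misses $E_0$.

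By [Mi, Corollary 6.8], $h$ can be approximated by a Morse function $h'$, uniformly on $N$ and in the $C^2$ sense on $N_c$. Choose $h'$ so that $|h'-h|<(\mathcal E-c)/3$, and so that its Hessian has positive trace on every $(\alpha+2)$-plane over $N_c$.

Let $a$ be a regular value of $h'$ in the middle third of $(-\mathcal E,-c)$, and put $M=\{h'\le a\}$. Then
$$K/C_p\subset M\subset N_c .$$
At a critical point in $M$, the Hessian is not negative definite on any $(\alpha+2)$-plane. So its index is at most $\alpha+1$. By Morse theory [Mi, §3], the compact set $M$ has the homotopy type of a finite CW complex of dimension at most $\alpha+1$.

Applying (G3) to the preimage of $M$ in $E$, and then (G1), gives $\gamma(K)\le\alpha+2$. This contradicts the definition of $\alpha$. ∎

Let $X\subset\Omega$ be a subshift and let $s>0$. An *$s$-family for $X$* is a sequence of compact invariant sets $Z_p\subset\Omega_p$, indexed by the large primes, such that:

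* every accumulation point of every sequence $z_p\in Z_p$ lies in $X$;
* $\liminf_{p\to\infty}\gamma(Z_p)/p\ge s$.

For $f:\Omega\to\mathbb R^k$ and $x\in\Omega_p$, write $f[x]=(f(\sigma^gx))_{g\in C_p}$.

**Proposition 3.2.** Let $(Z_p)$ be an $s$-family for $X$. Let $\pi:X\to W$ be an equivariant continuous map to a $\mathbb Z^d$-system $(W,T)$ with metric $\mathbf d$. Let $f':W\to\mathbb R^k$ be Lipschitz, and let $f:\Omega\to\mathbb R^k$ be a continuous extension of $f'\circ\pi$. Suppose there is $\rho>0$ with
$$\operatorname{sd}(f[x])\ge\rho\qquad\text{for all }p\text{ and all }x\in Z_p .$$
Then $W$ has an invariant measure of lower rate distortion dimension at least $s$ with respect to $\mathbf d$.

*Proof.* **The measure.** The set $K_p=\{f[x]:x\in Z_p\}$ is compact and invariant. By (G1), $\alpha_p:=\gamma(K_p)-3\ge\gamma(Z_p)-3$.

Apply Lemma 3.1 to $K_p$ with $t=1/p$. Lift the resulting measure along the surjection $Z_p\to K_p$, and average the lift over $C_p$. This gives a shift-invariant probability measure $\mu_p$ on $Z_p$. Pass to a subsequence along which $\mu_p$ converges weakly to a measure $\mu$. Then $\mu$ is invariant and supported on $X$.

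**Entropy at scale $\varepsilon$.** Let $0<\varepsilon<\rho/(2\sqrt k)$. Define $Q:\mathbb R^k\to\mathbb Z^k$ by $Q(y)=\lfloor(y-b)/\varepsilon\rfloor$, coordinatewise. Choose $b$ so that $f_*\mu$ gives no mass to the discontinuity set of $Q$. Put $\xi_u(x)=Q(f(\sigma^ux))$. These functions take finitely many values.

On $Z_p$, fixing all the values $(\xi_g)_{g\in C_p}$ confines $f[x]$ to a set of diameter at most $\sqrt k\,\varepsilon$. So for large $p$,
$$H_{\mu_p}\big((\xi_g)_{g\in C_p}\big)\ge\alpha_p\log\frac{\rho}{2\sqrt k\,\varepsilon}.$$

Let $F\subset\mathbb Z^d$ be finite, and write $\xi_F=(\xi_u)_{u\in F}$. For large $p$, the $p$ translates of $\theta_p(F)$ cover each element of $C_p$ exactly $|F|$ times. Shearer's inequality [CGFS] and invariance give
$$|F|\,H_{\mu_p}\big((\xi_g)_{g\in C_p}\big)\le p\,H_{\mu_p}(\xi_F).$$
By the choice of $b$, $H_{\mu_p}(\xi_F)\to H_\mu(\xi_F)$. Therefore
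$$H_\mu(\xi_F)\ge|F|\,s\log\frac{\rho}{2\sqrt k\,\varepsilon}.\tag{3}$$

**Rate distortion.** We finish with a standard quantization argument; compare [GK]. Let $F=\{0,\dots,L-1\}^d$. Let $\mathsf X$ have law $\pi_*\mu$, and let $(\mathsf Y_u)_{u\in F}$ be a reproduction with distortion $<\varepsilon$. Put
$$\xi'_u=Q(f'(T^u\mathsf X)),\qquad\zeta_u=Q(f'(\mathsf Y_u)).$$
The law of $\xi'_F$ is that of $\xi_F$ under $\mu$. If $\Lambda$ is the Lipschitz constant of $f'$, then
$$\|\xi'_u-\zeta_u\|_1\le k+\sqrt k\,\Lambda\,\mathbf d(T^u\mathsf X,\mathsf Y_u)/\varepsilon .$$
Every $\mathbb Z^k$-valued random variable $V$ satisfies $H(V)\le k\log3+\mathbb E\|V\|_1$. This follows by comparison with the probability distribution $3^{-k}2^{-\|v\|_1}$. Hence
$$I(\mathsf X;\mathsf Y)\ge H(\xi'_F)-\sum_{u\in F}H(\xi'_u-\zeta_u)\ge H(\xi'_F)-|F|\big(k\log3+k+\sqrt k\,\Lambda\big).$$
Together with (3), this gives $R(\mathbf d,\pi_*\mu,\varepsilon)\ge s\log(1/\varepsilon)-C$, with $C$ independent of $\varepsilon$. ∎

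**Corollary 3.3.** Suppose that a subshift $X\subset\Omega=([0,1]^m)^{\mathbb Z^d}$ has an $s$-family with $\operatorname{sd}(x)\ge\rho>0$ for all $p$ and all $x\in Z_p$. Then $\operatorname{rd}(X)\ge s$, and $X$ is not an inverse limit of systems of finite entropy.

*Proof.* Given a metric on $X$, choose a Lipschitz map $f':X\to\mathbb R^m$ with $|f'(x)-x_0|\le\rho/2$. By Tietze's theorem it extends to a continuous $f$ on $\Omega$ with the same bound. Then $\operatorname{sd}(f[x])\ge\rho/2$ on $Z_p$. Proposition 3.2, with $\pi$ the identity, gives the first assertion.

Suppose $X$ is an inverse limit of finite entropy systems. By Stone–Weierstrass, we can take the approximating map in the form $f'\circ\pi$, where $\pi$ maps $X$ to a system $W$ of finite entropy and $f'$ is Lipschitz on $W$. Proposition 3.2 then gives $W$ positive metric mean dimension. This contradicts finite entropy. ∎

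## 4. Proof of Theorem A

Let $\Omega=([0,1]^m)^{\mathbb Z^d}$. Write $x_{v,l}$ for the scalar entries of $x$, where $v\in\mathbb Z^d$ and $1\le l\le m$. For $i\ge1$ put
$$F_i=\{0,\dots,4^i-1\}^d,\qquad D_i=\frac1{2^i|F_i|}\mathbb Z\cap[0,1].$$
Note that $D_i\subset D_{i+1}$.

Colour the open intervals of $[0,1]\setminus D_i$ cyclically, from left to right, by the elements of $F_i$. Let $O_{i,v}$ be the union of the intervals of colour $v$. Points of $D_i$ have no colour at level $i$. Define
$$c_i(x)=\#\{(v,l):\ v\in F_i,\ 1\le l\le m,\ x_{v,l}\in O_{i,v}\},$$
$$X_m=\{x\in\Omega:\ c_i(\sigma^ux)\le m2^i\ \text{ for all }i\ge1,\ u\in\mathbb Z^d\}.$$
The sets $\{c_i>m2^i\}$ are open. So $X_m$ is closed and invariant, and it contains the zero configuration.

For fixed $i$, the sets $O_{i,v}$ are disjoint and do not contain $0$. Hence every invariant probability measure $\mu$ on $\Omega$ satisfies
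$$\int c_i\,d\mu=\sum_{l}\sum_{v\in F_i}\mu(x_{0,l}\in O_{i,v})\le m\,\mu(x_0\ne0).$$
Markov's inequality gives
$$\mu(c_i>m2^i)\le2^{-i}\mu(x_0\ne0).\tag{4}$$

### 4.1. The mean dimension is zero

Put $\phi_{i,v}(t)=|F_i|\cdot\operatorname{Leb}(O_{i,v}\cap[0,t])$. This function is continuous and nondecreasing, and it fixes each multiple of $2^{-i}$ in $[0,1]$. Thus $|\phi_{i,v}(t)-t|\le2^{-i}$. Moreover, $\phi_{i,v}(t)\in2^{-i}\mathbb Z$ whenever $t\notin O_{i,v}$.

Consequently, the map
$$x\mapsto\big(\phi_{i,v}(x_{v,l})\big)_{v\in F_i,\ 1\le l\le m}$$
sends $X_m$ into the $m2^i$-skeleton of the cubical grid of mesh $2^{-i}$. If $x$ and $y$ have the same image, then $\mathbf d^0(\sigma^ux,\sigma^uy)\le2^{1-i}$ for all $u\in\{i,\dots,4^i-1-i\}^d$. Hence
$$\operatorname{Widim}_\varepsilon\big(X_m,\mathbf d^0_{4^i-2i}\big)\le m2^i\qquad\text{whenever }2^{1-i}<\varepsilon .$$
Since $m2^i/(4^i-2i)^d\to0$, part 1 follows.

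### 4.2. The periodic points have almost full genus

**Lemma 4.1.** For each $\eta\in(0,1)$ there is $\rho>0$ with the following property. For every prime $p$ there is a compact invariant set $Z_p\subset X_m\cap\Omega_p$ such that
$$\gamma(Z_p)\ge m(p-1)-\eta p,\qquad\operatorname{sd}(x)=\rho\quad(x\in Z_p).$$

*Proof.* Choose $n$ with $2^{-n}\le\eta/2$, and an irrational $\tau\in(0,1)$. Choose $r>0$ so that, for each $i\le n$, the interval $[\tau-r,\tau+r]$ lies in a single set $O_{i,v}$. Put $\boldsymbol\tau=(\tau,\dots,\tau)\in\mathbb R^m$ and $\rho=r\sqrt{\eta/2}$.

The set of $x\in(\mathbb R^m)^{C_p}$ with mean $\boldsymbol\tau$ and $\operatorname{sd}(x)=\rho$ is a sphere. By (G4) it has genus $m(p-1)$.

By Chebyshev's inequality, each orbit in this sphere visits $\{|x_0-\boldsymbol\tau|>r\}$ at most $\eta p/2$ times. Delete the orbits that visit this set. By Lemma 2.1, the genus drops by at most $\eta p/2$.

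The remaining points lie in $\Omega_p$. At each level $i\le n$, all their entries have the same colour, so $c_i\le m$.

For $i>n$, apply (4) to the uniform measure on an orbit. It shows that each orbit visits $\{c_i>m2^i\}$ at most $2^{-i}p$ times. Delete the orbits that visit any of these sets. The genus drops by at most $2^{-n}p\le\eta p/2$, and what remains lies in $X_m$. ∎

Corollary 3.3 now gives $\operatorname{rd}(X_m)\ge m-\eta$ for every $\eta$. The metric $\mathbf d^0$ gives $\operatorname{rd}(X_m)\le m$. This proves part 2.

### 4.3. Factors

Replacing an entry by $0$ never increases any $c_i$. So the finitely supported points of $X_m$ are dense in $X_m$.

**Lemma 4.2.** If $x\in X_m$ is supported in a finite set $B$, then $x$ is joined to $0$ by a path in $X_m$ whose points are all supported in $B$.

*Proof.* Choose $n\ge1$ with $2^n\ge|B|$. The constraints of level at least $n$ hold for every configuration supported in $B$.

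For $i=n,n-1,\dots,1$ in turn, slide each scalar entry $t$ down to $\max(D_i\cap[0,t])$, moving one entry at a time. We check the constraints of level $j$ during stage $i$.

* If $j\le i$, then $D_j\subset D_i$. So no entry acquires a new colour of level $j$.
* If $i<j<n$, all entries except the moving one lie in $D_{i+1}\subset D_j$. So $c_j\le1$ on every translate.

Thus the path stays in $X_m$. At the end, all entries lie in $D_1$. Slide them to $0$ one at a time. During this last stage $c_j\le1$ for every $j$, on every translate. ∎

Let $\pi:X_m\to(W,T)$ be a nonconstant factor map, and let $\mathbf d$ be a metric on $W$. Put $f'(w)=\mathbf d(w,\pi(0))$, and extend $f'\circ\pi$ to a continuous function $f$ on $\Omega$.

By density, there is $x\in X_m$ with finite support $B$ and $f(x)=3\delta>0$. By Lemma 4.2 there is a path $z:[-1,1]\to X_m$, supported in $B$, with
$$z=0\ \text{ on }[-1,-\tfrac1{16}],\qquad z=x\ \text{ on }[\tfrac1{16},1].$$

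Choose $n$ with $|B|2^{-n}\le1/4$. Let $\Omega'=[-1,1]^{\mathbb Z^d}$. For a large integer $q$, define $\Psi:\Omega'\to\Omega$ by
$$\Psi(y)=\sum_{u\in\mathbb Z^d}\sigma^{-qu}z(y_u).$$
Take $q$ so large that no translate of $F_n$ meets two of the sets $B+qu$. By uniform continuity of $f$, we may also require
$$|f(\Psi y)-f(z(y_0))|\le\delta\qquad(y\in\Omega').\tag{5}$$
The map $\Psi$ is continuous, and $\Psi\circ\sigma^u=\sigma^{qu}\circ\Psi$. Every point $\Psi y$ satisfies the constraints of level at most $n$. Let $X'$ be the subshift $\Psi^{-1}(X_m)$.

We construct a $\frac12$-family for $X'$. Start with the sphere of vectors $y\in\mathbb R^{C_p}$ with mean $0$ and $\operatorname{sd}(y)=1/2$. It has genus $p-1$. Delete the orbits that visit $\{|y_0|>1\}$. This lowers the genus by at most $p/4$ and leaves a subset of $\Omega'_p$.

For $i>n$ consider the open set
$$U_i=\{y\in\Omega':\ c_i(\sigma^w\Psi y)>m2^i\text{ for some }w\in\{0,\dots,q-1\}^d\}.$$
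Fix $y\in\Omega'_p$, and choose $g\in C_p$ and $w\in\{0,\dots,q-1\}^d$ uniformly and independently. The law of $\sigma^w\Psi(\sigma^gy)$ is shift-invariant. Under it, the entry at the origin is nonzero with probability at most $|B|/q^d$.

By (4), at most $2^{-i}|B|p$ pairs $(g,w)$ satisfy $c_i(\sigma^w\Psi(\sigma^gy))>m2^i$. So the orbit of $y$ visits $U_i$ at most that many times. Delete the orbits that visit some $U_i$ with $i>n$. This leaves a compact invariant set $Z_p\subset X'$ with $\gamma(Z_p)\ge p/2-1$.

Let $y\in Z_p$. Since $|y_g|\le1$, the mean of $|y_g|$ is at least the mean of $y_g^2$, which is $1/4$. So the positive and negative parts of $y$ each have mean at least $1/8$. It follows that at least $p/16$ entries are $\ge1/16$, and at least $p/16$ entries are $\le-1/16$.

By (5), $f(\Psi(\sigma^gy))\ge2\delta$ at the first set of indices, and $f(\Psi(\sigma^gy))\le\delta$ at the second. Therefore $\operatorname{sd}\big((f\circ\Psi)[y]\big)\ge\delta/16$.

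Apply Proposition 3.2 to $\pi\circ\Psi:X'\to W$, where $W$ carries the action $u\mapsto T^{qu}$. That action has lower metric mean dimension at least $1/2$. For the original action we obtain
$$\underline{\operatorname{mdim}}_M(W,\mathbf d)\ge\frac1{2q^d}>0 .$$
This proves part 3 and completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

To remove periodic points we need one more constraint that costs little genus. Its proof is a discrete Sturm–Hurwitz argument.

**Lemma 5.1.** Let $Z\subset\Omega_p$ be compact and invariant, let $b:Z\to\mathbb R$ be continuous, and let $L\ge2$ be an integer. Put
$$h(x)=\max_{0\le l<L}b(\sigma^{le_1}x).$$
The set $Z'$ of points on whose orbits $h$ is constant satisfies $\gamma(Z')\ge\gamma(Z)-2p/L$.

*Proof.* Fix $x\in Z$. Put $H(g)=h(\sigma^gx)$, and let $\bar H$ be its mean. Suppose that $H$ is not constant.

The set $\{H>\bar H\}$ is a nonempty proper subset of $C_p$. Since $\theta_p(e_1)=1$, each of its points lies in an arc of $L$ consecutive points contained in the set. So it consists of $r\le p/L$ maximal arcs.

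Let $t_1,\dots,t_{2r}$ be the half-integers modulo $p$ at the ends of these arcs, and put
$$P(t)=\prod_{j=1}^{2r}\sin\frac{\pi(t-t_j)}p .$$
This is a real $p$-periodic trigonometric polynomial of degree $r$. Up to an overall sign, it is positive on $\{H>\bar H\}$ and negative on the rest of $C_p$. Hence $\sum_g(H(g)-\bar H)P(g)\ne0$. So some Fourier coefficient $\hat H(k)$ with $1\le k\le r$ is nonzero.

Thus $Z'$ is the zero set of the equivariant map $x\mapsto(\hat H(k))_{1\le k\le p/L}$. The target has real dimension at most $2p/L$ and no nonzero fixed vector. Now apply (2). ∎

Take $\rho$ and $Z_p$ from Lemma 4.1, with $\eta/2$ in place of $\eta$. Enumerate $\mathbb Z^d\setminus\{0\}$ as $u_1,u_2,\dots$. Choose $\delta_j>0$ and integers $L_j\ge2$ with
$$\sum_j\big(2m\delta_j+2/L_j\big)\le\eta/2 .$$
Define
$$h_j(x)=\max_{0\le l<L_j}|x_{le_1+u_j}-x_{le_1}|,$$
$$Y=\{x\in X_m:\ h_j(\sigma^ux)\ge\rho\delta_j\ \text{ for all }j\ge1,\ u\in\mathbb Z^d\}.$$
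The set $Y$ is closed and invariant. The action on it is free, since $\sigma^{u_j}x=x$ would give $h_j(x)=0$.

Let $J(p)$ be the largest $J$ such that $\theta_p(u_j)\ne0$ for all $j\le J$. Then $J(p)\to\infty$. For $x\in\Omega_p$ write
$$\hat x(k)=\frac1p\sum_gx_g\,e(-kg/p),\qquad e(t)=e^{2\pi\sqrt{-1}\,t}.$$
Let $Z'_p$ be the set of $x\in Z_p$ satisfying the following two conditions for every $j\le J(p)$:

* **(a)** $\hat x(k)=0$ for all $k\in C_p\setminus\{0\}$ with $\operatorname{dist}(k\theta_p(u_j)/p,\mathbb Z)\le\delta_j$;
* **(b)** $h_j$ is constant on the orbit of $x$.

For fixed $j$, condition (a) concerns a symmetric set of at most $2\delta_jp$ nonzero frequencies. It says that $x$ projects to zero in a real subrepresentation of dimension at most $2m\delta_jp$ with no nonzero fixed vector. By (2) and Lemma 5.1,
$$\gamma(Z'_p)\ge m(p-1)-\eta p .$$

Let $x\in Z'_p$ and $j\le J(p)$, and put $a=\theta_p(u_j)$. We have $|e(t)-1|\ge\operatorname{dist}(t,\mathbb Z)$. So Parseval's identity and (a) give
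$$\frac1p\sum_g|x_{g+a}-x_g|^2=\sum_{k\ne0}|e(ka/p)-1|^2\,|\hat x(k)|^2\ge\delta_j^2\rho^2 .$$
Hence $h_j\ge\rho\delta_j$ somewhere on the orbit of $x$. By (b), this holds on the whole orbit.

Since $J(p)\to\infty$, every accumulation point of the sets $Z'_p$ lies in $Y$. Thus $Y$ is nonempty and $(Z'_p)$ is an $(m-\eta)$-family for it. Also $\operatorname{mdim}(Y)=0$, because $Y\subset X_m$. Corollary 3.3 completes the proof. ∎

## 6. Proof of Theorem C

### 6.1. Induced actions

Let $(X,T)$ be a $\mathbb Z^d$-system, and let $G=\mathbb R^d$ or $\frac1n\mathbb Z^d$, normalized as in §2.1. Let $\tilde X$ be the quotient of $X\times G$ by the relations $[T^ux,t]=[x,t+u]$ for $u\in\mathbb Z^d$. The group $G$ acts by translation in $t$. This action is free if $T$ is free.

**Lemma 6.1.**

1. For each metric $\mathbf d$ on $X$ there is a metric $\tilde{\mathbf d}$ on $\tilde X$ with $\overline{\operatorname{mdim}}_M(\tilde X,\tilde{\mathbf d})\le\overline{\operatorname{mdim}}_M(X,\mathbf d)$.
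2. $\operatorname{mdim}(\tilde X)\ge\operatorname{mdim}(X)$, and $\operatorname{mdim}(\tilde X)=0$ if $\operatorname{mdim}(X)=0$.
3. $\operatorname{rd}(\tilde X)\ge\operatorname{rd}(X)$.

*Proof.* **Part 1.** Embed $(X,\mathbf d)$ isometrically in a Banach space. Choose finitely many Lipschitz functions $\beta_j\ge0$ on $\mathbb R^d$, each supported in a cube of side $1/2$, whose integer translates have no common zero. The map
$$[x,t]\mapsto\Big(t\bmod\mathbb Z^d,\ \Big(\sum_{u\in\mathbb Z^d}\beta_j(t-u)\,T^ux\Big)_j\Big)$$
is well defined and continuous. It is injective, because for each $j$ at most one coefficient $\beta_j(t-u)$ is nonzero, and for some $j$ one is.

Let $\tilde{\mathbf d}$ be the pulled-back product metric. There is an integer $C$ such that, for all $L$ and all $s,t\in G\cap[0,1]^d$,
$$\tilde{\mathbf d}_L([x,s],[y,t])\le C\Big(|s-t|+\max_{u\in\mathbb Z^d\cap[-C,L+C)^d}\mathbf d(T^ux,T^uy)\Big).\tag{6}$$
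Hence $S(\tilde X,\tilde{\mathbf d},3C\varepsilon)\le S(X,\mathbf d,\varepsilon)$.

**Part 2.** The inequality holds because $x\mapsto[x,0]$ is a $\mathbb Z^d$-equivariant embedding.

For the second assertion, cut $[0,1]^d$ into $2^d$ closed cubes $Q$ of side $1/2$. The sets $X\times(Q\cap G)$ embed in $\tilde X$ and cover it. By (6), each has $\operatorname{Widim}_\varepsilon$ at most $d+\operatorname{Widim}_{\varepsilon/C}(X,\mathbf d_{L+2C})$ with respect to $\tilde{\mathbf d}_L$. Taking the union of closed covers of these sets gives
$$\operatorname{Widim}_\varepsilon(\tilde X,\tilde{\mathbf d}_L)\le2^d\big(d+1+\operatorname{Widim}_{\varepsilon/C}(X,\mathbf d_{L+2C})\big).$$
The right side is $o(L^d)$ when $\operatorname{mdim}(X)=0$.

**Part 3.** Let $\tilde{\mathbf d}$ be any metric on $\tilde X$, and put $D=G\cap[0,1)^d$. Define a compatible metric on $X$ by
$$\mathbf d'(x,y)=\int_D\tilde{\mathbf d}([x,t],[y,t])\,dt .$$
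Let $\mathsf X$ have an invariant law $\mu$ on $X$, and let $\mathsf U$ be independent of $\mathsf X$ and uniform on $D$. The law $\tilde\mu$ of $[\mathsf X,\mathsf U]$ is $G$-invariant. The point $[\mathsf X,\mathsf U]$ determines the pair $(\mathsf X,\mathsf U)$.

Let $\mathsf Y$ be a reproduction of $[\mathsf X,\mathsf U]$ on $G\cap[0,L)^d$ with distortion $<\varepsilon$. For $u\in\{1,\dots,L-1\}^d$ and $y\in X$, put
$$\Delta_u(y)=\int_D\tilde{\mathbf d}\big([y,t],\mathsf Y_{u+t-\mathsf U}\big)\,dt .$$
Let $\mathsf Y'_u$ be the first minimizer of $\Delta_u$ in a fixed finite $\varepsilon$-net of $(X,\mathbf d')$. The triangle inequality gives
$$\mathbf d'(T^u\mathsf X,\mathsf Y'_u)\le2\Delta_u(T^u\mathsf X)+\varepsilon .$$

The point $[T^u\mathsf X,t]$ is the translate of $[\mathsf X,\mathsf U]$ by $u+t-\mathsf U$. The sets $u+D-\mathsf U$ are disjoint subsets of $[0,L)^d$. Hence $\sum_u\mathbb E\,\Delta_u(T^u\mathsf X)<\varepsilon L^d$.

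For large $L$, therefore, $\mathsf Y'$ reproduces $\mathsf X$ with distortion $<4\varepsilon$ on a cube of side $L-1$. Since $\mathsf Y'$ is a function of $(\mathsf Y,\mathsf U)$, the chain rule and independence give
$$I(\mathsf X,\mathsf U;\mathsf Y)\ge I(\mathsf X;\mathsf Y\mid\mathsf U)=I(\mathsf X;\mathsf Y,\mathsf U)\ge I(\mathsf X;\mathsf Y').$$
Thus $R(\tilde{\mathbf d},\tilde\mu,\varepsilon)\ge R(\mathbf d',\mu,4\varepsilon)$, and part 3 follows. ∎

For $G=2^{-j}\mathbb Z^d$, regard $\tilde X$ as a $\mathbb Z^d$-system through $u\mapsto2^{-j}u$, and call it $X^{[j]}$. This reparametrization multiplies all the dimensions of $\tilde X$ by $2^{-jd}$. The system $X^{[j]}$ factors onto $(\mathbb Z/2^j)^d$.

### 6.2. Gluing

Let $\mathbb O=\varprojlim(\mathbb Z/2^j)^d$ be the odometer. It is a free $\mathbb Z^d$-system of zero entropy.

**Lemma 6.2.** Let $0<c\le\infty$. For all large $j$, let $W_j$ be a free $\mathbb Z^d$-system that factors onto $(\mathbb Z/2^j)^d$ and has a metric $\mathbf d^{(j)}$ with $\overline{\operatorname{mdim}}_M<c$. Then there is a free system $W$ that contains every $W_j$, satisfies $\operatorname{mdim}(W)=\sup_j\operatorname{mdim}(W_j)$, and has a metric with $\overline{\operatorname{mdim}}_M\le c$.

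*Proof.* Normalize $\mathbf d^{(j)}$ to have diameter $<1$. If $c<\infty$, there is $C_j$ with
$$S(W_j,\mathbf d^{(j)},\varepsilon)\le c\log(1/\varepsilon)+C_j\qquad(0<\varepsilon<1),$$
and $S$ vanishes for $\varepsilon\ge1$. Multiplying $\mathbf d^{(j)}$ by a small constant, we may assume that $C_j=0$ and that the diameter is at most $2^{-j}$. If $c=\infty$, only the diameter condition is needed.

The sets $(\mathbb Z/2^j)^d$ are the levels of a rooted tree with boundary $\mathbb O$. Give two distinct points of the tree or its boundary distance $2^{-l}$, where $l$ is the level of their last common ancestor. Here a vertex counts as its own ancestor. This is a compact invariant ultrametric.

The set $W=\mathbb O\sqcup\bigsqcup_jW_j$ maps equivariantly to this space. For points with different images, use the distance between the images. For points of $W_j$ with the same image, use $\mathbf d^{(j)}$. This defines a compact metric $\mathbf d$ on $W$, and the action is continuous and free.

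Given $\varepsilon$, choose $J$ with $2^{-J}<\varepsilon$. The ancestors at level $J$ partition the clopen invariant set $\mathbb O\cup\bigcup_{j>J}W_j$ into finitely many clopen sets of diameter $<\varepsilon$. The action permutes these sets. So this part of $W$ contributes nothing to the width dimension or to $S$ at scale $\varepsilon$.

The rest of $W$ is a finite disjoint union of systems $W_j$. This gives the formula for the mean dimension. It also gives $S(W,\mathbf d,\varepsilon)\le\sup_jS(W_j,\mathbf d^{(j)},\varepsilon)\le c\log(1/\varepsilon)$. ∎

### 6.3. Completion of the proof

We first construct a free $\mathbb Z^d$-system $W'$ with $\operatorname{mdim}(W')=0$, with $\operatorname{rd}(W')\ge b$, and with a metric of upper metric mean dimension at most $b$.

If $b=0$, take $W'=\mathbb O$. Otherwise choose positive integers $m_j$, for large $j$, such that
$$m_j2^{-jd}<b,\qquad m_j2^{-jd}\to b .$$
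Let $Y_j\subset X_{m_j}$ be given by Theorem B with $\eta=1/2$. By Lemma 6.1, the system $Y_j^{[j]}$ has mean dimension zero, satisfies $\operatorname{rd}\ge(m_j-\tfrac12)2^{-jd}$, and has a metric with $\overline{\operatorname{mdim}}_M\le m_j2^{-jd}$. Lemma 6.2, with $c=b$, gives $W'$.

Next repeat the construction with $a$ in place of $b$, and with $([0,1]^{m_j})^{\mathbb Z^d}\times\mathbb O$ in place of $Y_j$. This product is free. Its mean dimension is $m_j$, and so is its metric mean dimension for the product metric. We obtain a free system $W''$ with $\operatorname{mdim}(W'')\ge a$ and a metric with $\overline{\operatorname{mdim}}_M\le a$. By (1), $\operatorname{mdim}(W'')=a$.

For $G=\mathbb Z^d$, take $X=W'\sqcup W''$. It has mean dimension $a$, satisfies $\operatorname{rd}(X)\ge b$, and has a metric with $\overline{\operatorname{mdim}}_M\le b$. The theorem follows from (1).

For $G=\mathbb R^d$, take the disjoint union of the two induced $\mathbb R^d$-systems. By Lemma 6.1 and (1), they have all the properties just listed for $W'$ and $W''$, so the same conclusion holds. ∎

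**Remark.** For $\mathbb Z$-systems, (1) and [GPW, (1.3)] give $\operatorname{mdim}(X)\le\operatorname{rd}(X)\le\dim(X,T)$, where $\dim(X,T)$ is Meyerovitch's dynamical dimension. For the free system of [DL], the three values are $0,0,\infty$ [Me]. Theorem C gives a free system with values $0,\infty,\infty$. So the minimax rate distortion dimension differs from both invariants, even on free systems.
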